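\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{defi}{Definition}
\newtheorem{tm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newenvironment{proof}{\noindent{\bf Proof}\enspace}{$\quad\Box$\medskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{center}
{\Large\bf Strongly regular graphs with any limiting density and eigenvalue ratio}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In this paper we construct strongly regular graphs whose edge density and ratio of restricted eigenvalues are simultaneously as close as we wish to any prescribed values. Equivalently, the pairs $(k/v,f/v)$, where $f$ is the multiplicity of the positive restricted eigenvalue, are dense in the unit square. The graphs are obtained by expanding orbit matrices with the help of Hermitian matrices having two eigenvalues. Further, we show that the redundancies of real equiangular tight frames are dense in $[1,\infty)$, and that the ratios $k/v$ of symmetric designs are dense in $[0,1]$.
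\end{abstract}

\bigskip

{\bf AMS classification numbers:} 05E30, 05B05, 05B20, 42C15.

\section{Introduction}

Standard facts on strongly regular graphs and two-graphs can be found in \cite{bvm}, and those on symmetric designs and Hadamard matrices in \cite{is}.

An SRG$(v,k,\lambda,\mu)$ is a $k$-regular graph on $v$ vertices in which two distinct vertices have $\lambda$ or $\mu$ common neighbours, according as they are adjacent or not. We denote its restricted eigenvalues by $r$ and $-m$, where $r\ge 0$, and the multiplicity of $r$ by $f$. The basic problem of the subject is to decide which parameters occur. Crnkovi\'c, Rukavina and \v Svob \cite{crs} settled the cases $(216,40,4,8)$ and $(540,187,58,68)$, and showed that certain orbit matrices of an SRG define smaller SRGs. Here we start from an orbit matrix and construct a larger graph, in order to study the problem for large $v$.

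If a family of SRGs has $v\to\infty$ and $(k/v,f/v)\to(p,\varphi)\in(0,1)^2$, then
$$\lambda\sim\mu\sim p^2v,\qquad rm\sim p(1-p)v,\qquad r/m\to(1-\varphi)/\varphi .$$
So the point $(p,\varphi)$ determines all the parameters to first order, and we ask which points occur. Graphs of Latin square type give the diagonal $\varphi=p$. Graphs of negative Latin square type, including the recent families in \cite{gol}, lie on the other diagonal. Polar spaces and the constructions of Wallis \cite{wallis}, Fon-Der-Flaass \cite{fdf} and Muzychuk \cite{muz} give further points, but to our knowledge only countably many points off the two diagonals have been obtained. We prove that every point occurs.

\begin{tm}\label{main}
Let $q$ be a prime, let $c$ be a positive multiple of $4$ with $2c<q$, and put $p=c/q$. There is a set of pairs $(\alpha,\beta)$ of positive integers, whose ratios $\alpha/\beta$ are dense in $(0,\infty)$, with the following property. For each pair and for infinitely many $d$ there is a primitive SRG with $r=q^{d-1}\alpha$, $m=q^{d-1}\beta$ and
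\begin{equation}\label{par}
k=\frac{r(m-p)}{1-p},\quad v=\frac{k+m}{p},\quad \mu=k-rm,\quad \lambda=\mu+r-m .
\end{equation}
Consequently, every point of $[0,1]^2$ is the limit of $(k/v,f/v)$ for a sequence of primitive SRGs with $v\to\infty$.
\end{tm}

A real equiangular tight frame (ETF) of $n$ vectors in $\mathbb{R}^D$ corresponds to a regular two-graph on $n$ points, and hence to an SRG with $k=2\mu$. In the infinite families known to us, such as those in \cite{gs,fmt}, a finite limit of the redundancy $n/D$ has the form $j$ or $j/(j-1)$ with $j$ an integer; see the discussion of known parameters in \cite{fj}.

\begin{tm}\label{etf}
The redundancies of real ETFs are dense in $[1,\infty)$.
\end{tm}

For families of symmetric $(v,k,\lambda)$ designs, the limits of $k/v$ known to us are also special numbers, such as $1/q$ in \cite{mcf} and $(q-1)/(2q)$ in \cite{chen}. We know of no earlier family with the limit $2/5$, for example.

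\begin{tm}\label{sym}
Let $q$ be a prime and $2\le c\le q-2$. There is an infinite family of symmetric designs with $k/v\to c/q$. Hence the ratios $k/v$ of symmetric designs are dense in $[0,1]$.
\end{tm}

Our starting point is the idea of \cite{gs,wallis,fdf,muz}: each point of a linear space is replaced by an affine space, and each line through that point receives its own parallel class of hyperplanes. We replace the lines by sparse Hermitian matrices with two eigenvalues. The main new ingredient is Lemma \ref{linked}, which lets us prescribe the density on every edge of such a matrix without changing the ratio of its eigenvalues.

We use Dirichlet's theorem on primes in arithmetic progressions, and the facts that $\ell+1$ is the order of a Hadamard matrix for every prime $\ell\equiv3\pmod4$ and that products of Hadamard orders are Hadamard orders. We also use the following two results.

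\begin{itemize}
\item[(A)] (Barber, K\"uhn, Lo and Osthus \cite{bklo}, after Wilson and Gustavsson.) For every graph $H$ with an edge there is $\varepsilon>0$ such that the following holds for large $n$. Let $G$ have $n$ vertices and minimum degree at least $(1-\varepsilon)n$. If the number of edges of $H$ divides that of $G$, and the greatest common divisor of the degrees of $H$ divides every degree of $G$, then the edges of $G$ decompose into copies of $H$.
\item[(B)] (Bollob\'as and Thomason \cite{bt}.) For every $n$, each sufficiently large Paley graph contains all graphs on $n$ vertices as induced subgraphs.
\end{itemize}

\section{SRGs from matrices with two eigenvalues}\label{sec-con}

We write $J$ for an all-one matrix and $\one$ for an all-one vector. For $\alpha,\beta>0$, an {\em $(\alpha,\beta)$-matrix} is a Hermitian matrix $M$ with $(M-\alpha I)(M+\beta I)=0$. If it has zero diagonal and entries $0,\pm1$, we call it a {\em signed $(\alpha,\beta)$-graph}. Its underlying graph is then regular of degree $\alpha\beta$.

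Throughout, $q$ is an odd prime and $\zeta=e^{2\pi i/q}$. For $0<z<q$, a {\em $z$-sum} is a number $\sum_{a\in D}\zeta^a$ with $D\subset\F_q$ and $|D|=z$. A $z$-sum is nonzero and determines $D$. It remains a $z$-sum after complex conjugation or multiplication by $\zeta$. A {\em $z$-matrix} is a matrix whose nonzero entries are $z$-sums.

\begin{defi}
An $(\alpha,\beta)$-gadget, for positive integers $\alpha$ and $\beta$, is an $(\alpha,\beta)$-matrix $M$ with zero diagonal in which every nonzero entry $M_{xy}$ is a $z_{xy}$-sum for some $z_{xy}$. Such a pair $xy$ is called an edge of size $z_{xy}$.
\end{defi}

The squared absolute values of the $q-1$ Galois conjugates of a $z$-sum add up to $z(q-z)$. Since $\sum_y|M_{xy}|^2=\alpha\beta$, the edges at any vertex $x$ of a gadget satisfy
\begin{equation}\label{energy}
\sum_y z_{xy}(q-z_{xy})=(q-1)\alpha\beta .
\end{equation}

Fix $0<c<q$, put $c'=q-c$, and let $Z\subseteq\{1,\dots,q-1\}\setminus\{c\}$.

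\begin{defi}
An $(\alpha,\beta)$-kit consists of $(\alpha,\beta)$-gadgets $H$ and $H_z$, $z\in Z$, of a common order $n_H$, such that all edges of $H$ have size $c$, the edges of size $z$ in $H_z$ form a nonempty induced subgraph $F_z$, and all other edges of $H_z$ have size $c$.
\end{defi}

\begin{tm}\label{con}
Fix an $(\alpha,\beta)$-kit, let $d$ be sufficiently large, and put $N=(q^d-1)/(q-1)$. Let $E$ be an integral $(\alpha,\beta)$-matrix with diagonal entries $-c$ and row sums $-\beta$, indexed by a set $X$. Suppose that
\begin{itemize}
\item[\rm(i)] $cc'|X|=q^d\alpha\beta+c'\beta-c\alpha$,
\item[\rm(ii)] the entries of $cJ+E$ lie in $\{0,c\}\cup Z$, and for each $z\in Z$ the pairs with entry $z$ form a graph that decomposes into copies of $F_z$,
\item[\rm(iii)] $n_H$ divides $N|X|$.
\end{itemize}
Then there is an SRG with $r=q^{d-1}\alpha$, $m=q^{d-1}\beta$ and parameters {\rm(\ref{par})}, where $p=c/q$.
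\end{tm}

\begin{proof}
Put $c_{xy}=c+E_{xy}$. We have $\sum_yE_{xy}^2=\alpha\beta-c(\alpha-\beta)$, so the number of nonzero entries in a row of $E$ is bounded independently of $d$. By (i),
\begin{equation}\label{total}
\sum_{y\in X}c_{xy}(q-c_{xy})=cc'|X|-(c'-c)\beta-\sum_yE_{xy}^2=N(q-1)\alpha\beta .
\end{equation}

We first place copies of the gadgets on $X$ so that every pair with $c_{xy}\ne0$ is an edge of exactly one copy, of size $c_{xy}$, and no other pair is used. Extend the copies of the graphs $F_z$ in (ii), one after another, to copies of $H_z$. Altogether at most $C|X|$ new vertices must be placed, where $C$ does not depend on $d$. Place each of them on a point that has so far been chosen at most $2C$ times; at least half of the points qualify. Then every point lies in a bounded number of copies. Hence we can also require the new point to differ from the earlier points of its copy, and to form with each of them an unused pair on which $E$ vanishes. Since $F_z$ is induced, every edge of size $c$ contains a new vertex, and so falls on an unused pair with $c_{xy}=c$.

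Let $x$ lie in $j_x$ of these copies, and let $G$ be the graph of the unused pairs with $c_{xy}=c$. By (\ref{energy}), $H$ is regular of degree $\Delta=(q-1)\alpha\beta/(cc')$. By (\ref{energy}) and (\ref{total}), the degree of $x$ in $G$ is $(N-j_x)\Delta$. The sum of the $j_x$ is a multiple of $n_H$, so by (iii) the number of edges of $G$ is a multiple of $n_H\Delta/2$. The complement of $G$ has bounded degree, and (A) decomposes $G$ into copies of $H$. Every point now lies in exactly $N$ gadgets.

For each $x$, assign to the $N$ gadgets $g$ through $x$ pairwise independent linear forms $\ell_{x,g}$ on $\F_q^d$. If $xy$ is an edge of $g$, let $D_{xy}\subset\F_q$ be the set determined by the $(x,y)$ entry of $g$, so that $D_{yx}=-D_{xy}$. Define a graph on $X\times\F_q^d$ by joining $(x,a)$ and $(y,b)$ when $xy$ is an edge of some gadget $g$ and
\begin{equation}\label{adj}
\ell_{y,g}(b)-\ell_{x,g}(a)\in D_{xy}.
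\end{equation}
Let $A$ be its adjacency matrix.

Let $e_x$ be the characteristic function of the fibre $\{x\}\times\F_q^d$. For $\tau\in\F_q^*$ and $g\ni x$, let $e_{x,g,\tau}$ take the value $\zeta^{\tau\ell_{x,g}(a)}$ at $(x,a)$ and vanish on the other fibres. These functions form an orthogonal basis and have equal norms. Because distinct forms at a point are independent, (\ref{adj}) gives
$$Ae_y=q^{d-1}\sum_xc_{xy}e_x,\qquad
Ae_{y,g,\tau}=q^{d-1}\sum_{x}\Big(\sum_{u\in D_{xy}}\zeta^{\tau u}\Big)e_{x,g,\tau},$$
where the second sum is over the neighbours of $y$ in $g$. Thus $q^{1-d}A$ is unitarily similar to the direct sum of $cJ+E$ and the Galois conjugates of all the gadgets. Galois conjugation preserves the equation $(M-\alpha I)(M+\beta I)=0$. So the graph is regular of degree $k=q^{d-1}(c|X|-\beta)=pv-m$, and its eigenvalues on $\one^\perp$ lie in $\{r,-m\}$. It is therefore strongly regular, and (\ref{par}) follows from (i). For large $d$ we have $0<\mu<k$, so it is primitive.
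\end{proof}

\begin{rem}
The fibres form an equitable partition whose quotient $q^{d-1}(cJ+E)$ is a column orbit matrix in the sense of {\rm\cite[Definition 1]{crs}}. We do not require the fibres to be the orbits of a group.
\end{rem}

\section{Gadgets from signed graphs}

\subsection{Signed graphs and blow-ups}

Our first signed graphs are the Johnson graphs, signed by the well-known Laplacian of a simplex.

\begin{lem}\label{johnson}
For all positive integers $a,b$ there is a signed $(a,b)$-graph $S(a,b)$. If $a$ is odd, its row sums are $-b$.
\end{lem}

\begin{proof}
Index the rows of $\partial_i$ by the $i$-subsets and its columns by the $(i-1)$-subsets of $\{1,\dots,a+b\}$. The $(T,T')$ entry is $(-1)^j$ if $T'$ is $T$ without its $j$th smallest element, and $0$ if $T'\not\subset T$. The usual identities
$$\partial_{a+1}\partial_a=0,\qquad \partial_a\partial_a^T+\partial_{a+1}^T\partial_{a+1}=(a+b)I$$
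show that $P=\partial_a\partial_a^T$ satisfies $P^2=(a+b)P$. Its diagonal entries are $a$ and its other entries are $0,\pm1$. Put $S(a,b)=aI-P$. If $a$ is odd, then $\partial_{a+1}\one=0$, so $P\one=(a+b)\one$.
\end{proof}

We also need the standard Clifford matrices
$$G_i=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(i-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes I_2^{\otimes(t-i)},\qquad 1\le i\le t .$$
They are symmetric, pairwise anticommuting signed permutation matrices of order $2^t$, with zero diagonals and disjoint supports. Hence $(\sum x_iG_i)^2=(\sum x_i^2)I$. In particular, $C_t=\sum G_i$ has entries $0,\pm1$ and $C_t^2=tI$.

The next lemma is a sparse form of the construction in \cite{gs}.

\begin{lem}\label{blow}
Let $M_1,\dots,M_h$ be $(\alpha,\beta)$-matrices of order $n$, and let $W$ be a square matrix with rows $w_1,\dots,w_h$ and $WW^*=wI$. For $L\ge nh$, form the block matrix indexed by $\{1,\dots,n\}\times\Z_L$ whose block in position $((x,s),(y,s'))$ is
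$$\sum_{i\,:\;s-s'\equiv i(x-y)}(M_i)_{xy}\,w_i^*w_i .$$
This is a $(w\alpha,w\beta)$-matrix of order $nhL$. The sum has at most one term if $x\ne y$, and is empty if $x=y$ and $s\ne s'$.
\end{lem}

\begin{proof}
The matrix equals $\sum_i\widetilde M_i\otimes w_i^*w_i$, where $\widetilde M_i$ is the direct sum of $L$ copies of $M_i$, one for each value of $s-ix$. The matrices $w^{-1}w_i^*w_i$ are mutually orthogonal projections with sum $I$. The last statement follows from $L\ge nh$.
\end{proof}

If all $M_i$ equal $M$, we speak of a {\em blow-up of $M$ by $W$}. If $W$ is a Hadamard matrix of order $h$ with all-one first row, $M_1=M$, and the other $M_i$ equal a matrix $M'$ with zero diagonal, we denote the result by $M*_hM'$. Its diagonal blocks are $M_{xx}J$. Every other nonzero block is $M_{xy}J$ or $M'_{xy}w_i^Tw_i$ with $x\ne y$ and $i>1$. If $M$ has row sums $\sigma$, then $M*_hM'$ has row sums $h\sigma$.

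\subsection{Unitary matrices from roots of unity}

Call a positive integer {\em smooth} if it has no prime factor greater than $q$. A nonzero rational number is smooth if its absolute value is a quotient of smooth integers. We shall repeatedly use the following observation: if $V_1,\dots,V_n$ are unitary matrices of the same order, then the block matrix $[M_{xy}V_x^*V_y]$ is unitarily similar to $M\otimes I$.

\begin{lem}\label{rescale}
Let $\rho_{xy}=\rho_{yx}$, $1\le x<y\le n$, be smooth rational numbers. There are a smooth integer $\theta$ and unitary matrices $V_1,\dots,V_n$ of a common smooth order such that $\theta\rho_{xy}V_x^*V_y$ is a $1$-matrix for all $x\ne y$. If all $\rho_{xy}=\pm1$, then $\theta$ can be taken to be a power of $q$.
\end{lem}

\begin{proof}
Suppose first that all $\rho_{xy}=\pm1$. Let $Q$ be a large even power of $q$, and let $\psi$ and $\eta$ be the canonical additive character and the quadratic character of $\F_Q$. The Gauss sum $\gamma=\sum_u\psi(u^2)$ equals $\pm\sqrt Q$. By (B), there are distinct $a_x\in\F_Q$ with $\eta(a_y-a_x)\gamma=\rho_{xy}\sqrt Q$. Let $V_x$ have $(u,b)$ entry $Q^{-1/2}\psi(a_xu^2+bu)$; these are the mutually unbiased bases of \cite{wf}. Completing the square, the $(b,b')$ entry of $V_x^*V_y$ is
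$$Q^{-1}\eta(a_y-a_x)\,\gamma\,\psi\Big(-\frac{(b'-b)^2}{4(a_y-a_x)}\Big).$$
So $\theta=\sqrt Q$ works.

In general we may assume $n\ge3$, by adding indices. Choose a smooth integer $T$ such that all $t_{xy}=T/|\rho_{xy}|$ and $\theta'=T^{-1}\prod_{x<y}t_{xy}$ are integers. Fix a pair $\{x,y\}$ and put $t=t_{xy}$. Partition the indices into $\{x,y\}$ and $n-2$ singletons. To each index in the $j$th class assign the Kronecker product of $n-1$ factors in which the $j$th is $t^{-1/2}C_t$ and the others are $I$. For the matrices $O,O'$ assigned to two distinct indices, $O^TO'=I$ if these indices are $x$ and $y$. Otherwise $O^TO'$ has entries $0,\pm1/t$.

Let $O_x$ be the Kronecker product of the matrices assigned to $x$, taken over all pairs. Then $\theta'\rho_{xy}O_x^TO_y$ has entries $0,\pm1$. Apply the first case to the set of all columns $(x,i)$ of all the $O_x$, prescribing these signs wherever they are nonzero. This gives unitary matrices $V_{x,i}$. The matrices $V_x=(O_x\otimes I)\bigoplus_iV_{x,i}$ are as required.
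\end{proof}

The next lemma can be viewed as a sparse analogue, with arbitrary block sizes, of a linked system of symmetric designs (see \cite{cam}).

\begin{lem}\label{linked}
Let $z_{xy}=z_{yx}\in\{1,\dots,q-1\}$ be given for $1\le x<y\le n$. There are a smooth integer $\theta$ and unitary matrices $U_1,\dots,U_n$ of a common smooth order such that $\theta U_x^*U_y$ is a $z_{xy}$-matrix for all $x\ne y$.
\end{lem}

\begin{proof}
Fix a pair $\{x,y\}$, put $z=z_{xy}$ and $\kappa=qz(q-z)$, and choose a $z$-subset $D$ of $\F_q$. Let $\phi$ take the value $q-z$ on $D$ and $-z$ elsewhere on $\F_q$. Then $\sum\phi=0$ and $\sum\phi^2=\kappa$. For $u\in\F_q$, the matrix
$$R_u=\frac1\kappa\sum_{i=1}^{q\kappa}\phi(u+i)\,G_i$$
is therefore orthogonal, and its nonzero entries are smooth rationals. Let $R$ be the block diagonal matrix indexed by $\F_q^2$ whose block at $(u,u')$ is $R_u$. Let $\Phi$ be the unitary block matrix with blocks $q^{-1}\zeta^{us+u's'}I$.

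Every nonzero entry of $\Phi$ or $R\Phi$ is a smooth rational times a power of $\zeta$. The $G_i$ have disjoint supports, so every nonzero entry of $\Phi^*R\Phi$ has the form
$$\pm\frac1{q\kappa}\sum_{u\in\F_q}\phi(u+i)\zeta^{us}.$$
This expression vanishes for $s=0$, and equals $\pm\kappa^{-1}\sum_{u\in D-i}\zeta^{us}$ for $s\ne0$. Hence every nonzero entry of $\Phi^*R\Phi$ is a smooth rational times a $z$-sum.

Assign $\Phi$ to $x$, $R\Phi$ to $y$, and $I$ to all other indices. Let $Y_x$ be the Kronecker product of the matrices assigned to $x$, taken over all pairs. In $Y_x^*Y_y$, only the factor belonging to the pair $\{x,y\}$ contributes a $z_{xy}$-sum. All other factors contribute smooth rationals and powers of $\zeta$. So every nonzero entry of $Y_x^*Y_y$ is a smooth rational times a $z_{xy}$-sum. Apply Lemma \ref{rescale} to the set of all columns $(x,i)$ of all the $Y_x$, with these rationals as the numbers $\rho$ and with $\rho=1$ for the remaining pairs. Then put $U_x=(Y_x\otimes I)\bigoplus_iV_{x,i}$.
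\end{proof}

Write $n_q$ for the largest power of $q$ dividing an integer $n$.

\begin{lem}\label{weight}
Let $w_0$ and $K_1$ be positive integers with $q\mid K_1$. For every large multiple $e$ of $q-1$ there is a square $1$-matrix $W$ with $WW^*=w_0K_1^eI$ whose order $h$ satisfies $h_q\le C\,(K_1)_q^{e/2}$. Here $C$ does not depend on $e$.
\end{lem}

\begin{proof}
Say that $W$ has weight $w$ if $WW^*=wI$. We take a Kronecker product of three kinds of $1$-matrices.

First, Lemma \ref{rescale} applied to the signs of $C_{w_0}$ gives one of weight $w_0Q$, for some even power $Q$ of $q$. We use it once.

Second, let $\ell\ne q$ be a prime and let $\chi$ be a multiplicative character of order $q$ of $\F_{\ell^{q-1}}$, with $\chi(0)=0$. Index rows and columns by representatives of the points of the projective line over this field. The generalized conference matrix $[\chi(\det(x,y))]$ has weight $\ell^{q-1}$, and its order $\ell^{q-1}+1$ is prime to $q$. These matrices supply the part of $K_1^e$ prime to $q$.

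Third, index rows and columns by $\Z_{q+1}\times\F_q$. Let the $((i,a),(j,b))$ entry be $0$ if $i=j$ and $\zeta^{(a+b)t}$ otherwise, where $t\in\{1,\dots,q\}$ represents $j-i$. Rows with different $i$ are orthogonal, as is seen by summing over $b$. Distinct rows with the same $i$ are orthogonal, as is seen by summing over $j$. This matrix has weight $q^2$ and order $q(q+1)$. Its powers supply the remaining factor $(K_1)_q^e/Q$.
\end{proof}

\subsection{Construction of kits}

\begin{lem}\label{tile}
Let $F$ be a $\rho$-regular bipartite graph with $\nu$ vertices on each side, $\rho\ge1$. Then $K_{\nu\rho,\,\nu\rho^\nu}$ decomposes into copies of $F$.
\end{lem}

\begin{proof}
Label both sides of $F$ by $\Z_\nu$. For each right vertex $j$, choose a map $\kappa_j:\Z_\nu\to\Z_\rho$ that is bijective on the neighbourhood of $j$. For $s\in\Z_\nu$ and $a\in\Z_\rho^{\,\Z_\nu}$, send the left vertex $i$ to $(i+s,a_{i+s})$. Send the right vertex $j$ to $(j,b)$, where $b_{i+s}=a_{i+s}-\kappa_j(i)$ for all $i$. An edge of this copy joins $(i',u)$ to $(j,b)$ only if it comes from the unique neighbour $i$ of $j$ with $\kappa_j(i)=u-b_{i'}$. This determines $s=i'-i$ and then $a$. So every pair is covered exactly once.
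\end{proof}

\begin{tm}\label{kit}
Fix $q$, $c$, $Z$ and a signed $(\alpha_1,\beta_1)$-graph $S$, where $\alpha_1,\beta_1$ are integers. There is a smooth integer $K_0$ with the following property. If $K_1$ is a positive multiple of $K_0$, $e$ is a large multiple of $q-1$, and $K=K_1^{1+e}$, then there is a $(K\alpha_1,K\beta_1)$-kit such that $(n_H)_q$ divides $K$, and $K_{K/2,K/2}$ decomposes into copies of $F_z$ for each $z\in Z$. If $S$ is bipartite, then so is $H$.
\end{tm}

\begin{proof}
Lemma \ref{rescale}, applied to the signs of $S$, gives a $(\theta_0\alpha_1,\theta_0\beta_1)$-gadget $M_0$ with all edges of size $1$, where $\theta_0$ is a power of $q$. Take as colours the vertices of $M_0$, together with two extra colours $z',z''$ for each $z\in Z$. Apply Lemma \ref{linked} to the colours, with size $z$ on each pair $\{z',z''\}$ and size $c$ on all other pairs. We obtain $\theta$ and unitary matrices $U_x$ of smooth order $\nu$.

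Let $F_z$ be the bipartite graph formed by the nonzero entries of $U_{z'}^*U_{z''}$. As in (\ref{energy}), it is regular of degree $\rho_z=(q-1)\theta^2/(z(q-z))$, which is smooth. Put
$$K_0=2q\theta\theta_0\nu\prod_{z\in Z}\rho_z^{\,\nu}.$$
By Lemma \ref{tile}, $K_{K/2,K/2}$ decomposes into copies of each $F_z$.

Take $W$ from Lemma \ref{weight} with $w_0=K_1/(\theta\theta_0)$. Let $M$ be a blow-up of $M_0$ by $W$, with $L$ prime to $q$. Then $M$ is a $(K\alpha_1/\theta,K\beta_1/\theta)$-gadget with all edges of size $1$. For any proper colouring $\pi$ of $M$, the block matrix
$$\big[\,\theta M_{xy}\,U_{\pi(x)}^*U_{\pi(y)}\,\big]$$
is a $(K\alpha_1,K\beta_1)$-gadget. To obtain $H$, colour each vertex by the vertex of $M_0$ from which it arose. To obtain $H_z$, change the colours of the two ends of a single edge to $z'$ and $z''$. The edges of size $z$ then form one induced copy of $F_z$.

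The common order $n_H$ satisfies $(n_H)_q\le C'(K_1)_q^{e/2}$ with $C'$ independent of $e$, so $(n_H)_q$ divides $K$ for large $e$. Finally, $H$ has a homomorphism to $S$, which proves the last statement.
\end{proof}

\section{SRGs from orbit matrices}

It remains to construct the matrix $E$ and to meet the divisibility conditions of Theorem \ref{con}.

\medskip

\noindent{\bf Proof of Theorem \ref{main}}\enspace Put $Z=\{c-1,c+1,2c\}$.

{\it Step 1: the ratio.} Choose integers $a>c$ and $b>0$, with $a$ odd, such that $\delta=ca-c'b$ and $cq-\delta$ are both prime to $q!$. Modulo $2$, it suffices to take $a$ and $b$ odd. Modulo an odd prime, $\delta$ must avoid at most two classes, and it can take any value because $\gcd(c,c')=1$. So all large pairs $(a,b)$ in a suitable residue class modulo $q!$ are allowed, and their ratios $a/b$ are dense in $(0,\infty)$.

By taking direct sums, assume that $S(a,b)$ and $S(a-c,b+c)$ have a common order $n_1n_2$, where $n_1$ is smooth and $n_2>1$ is prime to $q!$. Put $P=q!\,qc^2c'n_1$, and choose a large $t$ with
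\begin{equation}\label{tcong}
t\delta\equiv cq\pmod P,\qquad t\equiv0\pmod{n_2}.
\end{equation}
These conditions make $t-1$ prime to $Pn_2$ and congruent to $3$ modulo $4$. By Dirichlet's theorem we may take $t-1$ prime, so $t$ is a Hadamard order. The largest smooth divisor of $t$ is $cq$. Put
$$\alpha_1=ta-c,\qquad \beta_1=tb+c .$$
Then $\alpha_1/\beta_1$ is as close to $a/b$ as we wish, and $c'\beta_1-c\alpha_1=cq-t\delta$.

{\it Step 2: two small matrices.} Define
\begin{align*}
E_0&=S(a,b)*_tS(a,b)-cI,\\
E_0'&=\big(S(a-c,b+c)+cI\big)*_tS(a,b)-cI,
\end{align*}
using the same power of $n_2$ as $L$ in both. These are $(\alpha_1,\beta_1)$-matrices of the same order $s=n_1n_2tL$. The matrix $E_0$ has diagonal entries $-c$, other entries $0,\pm1$, and row sums $-\beta_1$. The matrix $E_0'$ has zero diagonal and entries $0,\pm1,c$. Moreover, $cc's$ divides $PB$ for an integer $B$ that is prime to $q!$ and all of whose prime factors divide $t$.

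{\it Step 3: the kit.} Take $K_0$ from Theorem \ref{kit} for $S=S(\alpha_1,\beta_1)$. Modulo each prime factor of $B$ we have $\alpha_1\beta_1\equiv-c^2\not\equiv0$. As $PK_0$ is smooth, we can therefore solve
\begin{equation}\label{kcong}
K_1\equiv0\pmod{PK_0},\qquad K_1\alpha_1\beta_1\equiv t\delta-cq\pmod B .
\end{equation}
Modulo each prime factor of $B$, the second congruence gives $cK_1\equiv q$ and $c(K_1-1)\equiv c'$. So both $K_1$ and $K_1-1$ are prime to $B$, and we may take $K_1-1$ to be a prime congruent to $3$ modulo $4$.

Let $e$ be a large multiple of $q-1$ with $K_1^e\equiv1\pmod B$. Then $K=K_1^{1+e}$ is a Hadamard order and also satisfies (\ref{kcong}). Theorem \ref{kit} gives an $(\alpha,\beta)$-kit with $\alpha=K\alpha_1$ and $\beta=K\beta_1$.

{\it Step 4: the orbit matrix.} For every large $L$, the matrix $E=E_0*_KE_0'$ is an $(\alpha,\beta)$-matrix of order $KsL$ with row sums $-\beta$. Its diagonal blocks are $-cJ$, and its entries are $0,\pm1,\pm c$. Each nonzero off-diagonal block is constant, or is a multiple of $w_i^Tw_i$, where $w_i$ has $K/2$ entries of each sign. Hence, for $z\in Z$, the pairs with entry $z$ in $cJ+E$ decompose into graphs $K_{K/2,K/2}$, and so into copies of $F_z$. This is condition (ii) of Theorem \ref{con}.

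Let $d$ be large, with $q^d\equiv1$ modulo $(q-1)B\,n_H/(n_H)_q$. Condition (i) asks for the order
$$|X|=K\cdot\frac{q^dK\alpha_1\beta_1+cq-t\delta}{cc'} .$$
By (\ref{tcong}) and (\ref{kcong}), the numerator is divisible by $P$ and by $B$, hence by $cc's$. So this order is a large multiple of $Ks$ and is attained by a suitable $L$. Condition (iii) holds because $(n_H)_q$ divides $K$ and $n_H/(n_H)_q$ divides $N$. Theorem \ref{con} now gives the graphs.

{\it Step 5: the limit points.} From $k+fr-(v-1-f)m=0$ and $k+m=pv$ we obtain $f=(m-p)v/(r+m)$. Therefore
$$\Big(\frac kv,\frac fv\Big)\longrightarrow\Big(\frac cq,\frac{\beta}{\alpha+\beta}\Big)\qquad(d\to\infty).$$
These points are dense in $[0,\frac12]\times[0,1]$. Passing to complements replaces a limit point $(p,\varphi)$ by $(1-p,1-\varphi)$. The set of limit points is closed, so it is the whole square. $\quad\Box$

\begin{rem}
The graphs constructed here are very large. The proof decides no entry of the tables of small parameters in {\rm\cite{bvm}}, and it does not explain the examples of {\rm\cite{crs}}.
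\end{rem}

\section{Two-graphs and symmetric designs}

\subsection{Regular two-graphs}

In this case the signed graphs themselves serve as gadgets.

\begin{lem}\label{had}
If $32\mid P$ and $32\mid h_0$, then there are infinitely many Hadamard orders $h\equiv h_0\pmod P$.
\end{lem}

\begin{proof}
Choose $\epsilon\in\{0,1\}$ so that $h_1=h_0/2^\epsilon\not\equiv2\pmod3$. We solve $xy\equiv h_1\pmod P$ with $x-1$ and $y-1$ prime to $P$. Modulo the power of $2$ in $P$, take $x=4$ and $y=h_1/4$. Modulo the power of an odd prime $\ell$ in $P$, take $x\not\equiv0,1,h_1\pmod\ell$ and $y=h_1x^{-1}$. Both $x$ and $y$ are multiples of $4$. By Dirichlet's theorem, we may take $x-1$ and $y-1$ to be arbitrarily large primes. Put $h=2^\epsilon xy$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{etf}}\enspace Let $b-a$ be odd, and let $S(a,b)$ have order $n_0$. Choose a large multiple $t$ of the odd part of $n_0$ with $t(b-a)\equiv-2\pmod{32}$. Put $\alpha=ta-1$ and $\beta=tb+1$. Then $32\mid\beta-\alpha$, and $\alpha\beta$ is prime to $2n_0$.

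Let $E_0$ be a blow-up of $S(a,b)$ by $C_t$, with $L$ a power of $2$. It is a signed $(\alpha+1,\beta-1)$-graph whose order $s$ is prime to $\alpha\beta$. Let $H=S(\alpha,\beta)$ have order $n'n''$, where $n'$ is prime to $\alpha\beta$ and all prime factors of $n''$ divide $\alpha\beta$. By Lemma \ref{had}, there are arbitrarily large Hadamard orders $h$ with
$$h\alpha\beta+\beta-\alpha\equiv0\pmod{32sn'},\qquad h\equiv1\pmod{n''}.$$

Let $|X|=h\alpha\beta+\beta-\alpha$, and let $E$ be a direct sum of copies of the $(\alpha,\beta)$-matrix $E_0-I$, indexed by $X$. The pairs on which $E$ vanishes form a regular graph of degree
$$|X|-1-(\alpha+1)(\beta-1)=(h-1)\alpha\beta .$$
Since $n'n''$ divides $(h-1)|X|$, (A) decomposes this graph into copies of $H$, with $h-1$ copies through each point.

Take a Hadamard matrix of order $h$ with all-one first row. For each $x$, assign its other rows $w_{x,g}$ bijectively to the copies $g$ through $x$. Let $T$ be the block matrix whose $(x,y)$ block is $E_{xy}J$ if $E_{xy}\ne0$, and is $g_{xy}w_{x,g}^Tw_{y,g}$ if $xy$ is an edge of the copy $g$. In the basis given by the Hadamard rows, $T/h$ is the direct sum of $E$ and the copies of $H$.

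Thus $T+I$ is a Seidel matrix of order $n=h|X|$ with the two eigenvalues $h\alpha+1$ and $1-h\beta$. It follows that $I+(T+I)/(h\beta-1)$ is the Gram matrix of a real ETF. Comparing traces, its redundancy is $h(\alpha+\beta)/(h\beta-1)$. For large $t$ and $h$ this is close to $1+a/b$, and these numbers are dense in $[1,\infty)$. $\quad\Box$

\subsection{Symmetric designs}

\noindent{\bf Proof of Theorem \ref{sym}}\enspace Put $Z=\{c-1,c+1\}$, and let $h$ be a Hadamard order divisible by $4cc'$. The matrix $E_1=S(1,1)*_hS(1,1)$ has row sums $-h$ and satisfies $E_1^2=h^2I$. A blow-up $E_2$ of $S(1,1)$ by $E_1$ is a bipartite signed $(h^2,h^2)$-graph, and the formula in the proof of Lemma \ref{blow} shows that its row sums are $-h^2$.

Apply Theorem \ref{kit} to $E_2$, with $K_1$ a Hadamard order. We obtain a Hadamard order $K$ and an $(\alpha,\alpha)$-kit, where $\alpha=Kh^2$ and $H$ is bipartite. The signed $(\alpha,\alpha)$-graph $E_2*_KE_2$ has row sums $-\alpha$ and order $4hKL_1L_2L_3$, where the $L_i$ come from the three uses of Lemma \ref{blow}. We may take all $L_i$ to be powers of $2$, or all to be powers of $3$. The ratio $\alpha$ and the kit remain valid for both choices. By forming direct sums, we obtain such a signed graph $E$ of any order that is a large multiple of $4hK$. In particular, for large $d$ we can take
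$$|X|=\alpha(q^d\alpha+c'-c)/(cc').$$
Choose $d$ so that $n_H/(n_H)_q$ divides $N$. Conditions (i)--(iii) of Theorem \ref{con} and equation (\ref{total}) then hold as before, with $\beta=\alpha$.

The only difference is that now $c_{xx}=c$, so the diagonal must be covered too. We therefore allow a vertex of a gadget to occupy one point as a row and another as a column. Split $X$ into pairs $\{x,x'\}$, and place three copies of $H$ for each pair.

In the first copy, take an edge $uu'$. Put $u$ in row $x$ and column $x'$, and put $u'$ in row $x'$ and column $x$. Let the other neighbours of $u$ and $u'$ be placed on the sets $Y$ and $Y'$, respectively. These sets are disjoint and independent because $H$ is bipartite. Choose one further point $y_0$. In the second copy, put one vertex in row $x'$ and column $x$, and its neighbours on $Y\cup\{y_0\}$. In the third copy, put one vertex in row $x$ and column $x'$, and its neighbours on $Y'\cup\{y_0\}$. All the remaining vertices go to further distinct points. The points other than $x$ and $x'$ are chosen greedily, as in the proof of Theorem \ref{con}.

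Together, the three copies cover $(x,x)$, $(x',x')$ and a symmetric set of off-diagonal positions, each exactly once. Every point occurs equally often as a row and as a column. We can therefore place the gadgets $H_z$ and apply (A) exactly as before. Every point then occurs in $N$ gadgets as a row and in $N$ gadgets as a column.

Assign linear forms separately for rows and for columns, and define a $(0,1)$-matrix $A$ by (\ref{adj}). With respect to the resulting two orthogonal bases, $q^{1-d}A$ is the direct sum of $cJ+E$ and the Galois conjugates of the gadgets. Hence $A$ has order $v=q^d|X|$, its row and column sums are $k=q^{d-1}(c|X|-\alpha)$, and $AA^T$ acts on $\one^\perp$ as the scalar $q^{2d-2}\alpha^2$. So $A$ is the incidence matrix of a symmetric design, and $k/v\to c/q$. $\quad\Box$

\end{document}
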